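\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\cc}{\mathfrak c}
\newcommand{\U}{\mathcal U}

\begin{document}

\title{Asymptotic cones of Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Preliminaries}

Thompson's groups $F<T<V$ are finitely presented groups of piecewise affine bijections of $[0,1)$. We refer to \cite{CFP} for their basic theory and recall only what is used below. For a finite binary word $u$, let $[u)$ be the half-open dyadic interval with address $u$, and let $\iota_u$ be the increasing affine bijection from $[0,1)$ onto $[u)$. The leaves of a finite full binary tree give a partition of $[0,1)$ into such intervals. A \emph{tree diagram} consists of two such trees and a matching between their leaves. It defines the bijection $g$ with $g\iota_u=\iota_v$ whenever the leaf $u$ of the first tree is matched with the leaf $v$ of the second. (Maps are composed from right to left.) These bijections form the group $V$. Those which preserve the cyclic order of $[0,1)$ form $T$, and the increasing ones form $F$.

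Every $g\in V$ has a unique diagram with the fewest leaves, called \emph{reduced}. We write $\N(g)$ for the number of leaves in either of its trees. A word $u$ is an interior vertex of the first tree of the reduced diagram exactly when $g\iota_u$ is not of the form $\iota_v$.

The large-scale geometry of a group with a left-invariant metric $d$ is reflected in its asymptotic cones. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ and numbers $d_n\ge2$ tending to infinity. Call a sequence $(g_n)$ in the group \emph{admissible} if $d(1,g_n)/d_n$ is bounded. The \emph{asymptotic cone} is the set of admissible sequences with the distance $\lim_\omega d(g_n,h_n)/d_n$, sequences at distance zero being identified. It is a complete metric space. We write $[g_n]$ for the point defined by $(g_n)$. By homogeneity, nothing is lost by taking the identity as the base point.

Three things are known about the topology of the cones of $F$ and $T$. They are infinite dimensional, because $F$ and $T$ contain undistorted free abelian groups of every rank \cite{Bur,BCST}. They are simply connected, by the quadratic isoperimetric inequalities of Guba \cite{Guba} and Migliorini \cite{Mig} and a theorem of Papasoglu \cite{Pap}. Finally, Golan and Sapir \cite{GS} proved that $F$, $T$ and $V$ have linear divergence, which by \cite{DMS} means that their cones have no cut points. (See \cite{Sheng} for extensions to related groups.)

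These facts do not say what the cones are, or even whether they depend on $\omega$ and $(d_n)$. Such dependence does occur for finitely presented groups \cite{OS}. Classes for which the cones have been identified include:
\begin{itemize}
\item virtually nilpotent groups, whose cones are homeomorphic to Euclidean spaces \cite{Pansu};
\item non-elementary hyperbolic groups, whose cones are universal $\mathbb R$-trees \cite{DP};
\item groups hyperbolic relative to abelian subgroups, whose cones are tree-graded over Euclidean pieces \cite{Sisto}.
\end{itemize}

In this paper we identify the cones of $F$ and $T$. Let $\cc$ be the cardinality of the continuum. The main result (Corollary \ref{cor:main}) is:
\begin{quote}
\emph{Every asymptotic cone of $F$ and every asymptotic cone of $T$ is homeomorphic to the Hilbert space $\ell^2(\cc)$.}
\end{quote}
In particular, each of these groups has only one cone up to homeomorphism, and the two cones are the same. We know of no earlier example of a finitely generated group whose cone was shown to be homeomorphic to an infinite dimensional Hilbert space.

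The proof also gives a version of linear divergence in all dimensions. In a cone of $F$ or $T$, a sphere which avoids a metric ball can be filled outside a proportionally smaller ball, with constants independent of the dimension of the sphere (Theorem \ref{thm:div}). For $V$ we obtain less: no separable subset, and indeed no subset of density less than $\cc$, disconnects a cone of $V$ (Theorem \ref{thm:V}).

Here is an outline. An element $g$ is encoded by the binary tree of maps $g\iota_u$, which we call charts. This is the description behind Farley's proper action on Hilbert space \cite{Farley}; see also \cite{Hughes}. The elements which contain a prescribed system of charts form a set with a contractible limit in the cone. To contract it, we dismantle the top of the tree and rebuild it as a compressed binary search trie in the sense of \cite{Mor}. Given finitely many elements with weights, we keep the charts of weight at least $2/3$, as one does for majority consensus trees \cite{MM}. This fills simplices with a bound independent of their dimension, and shows that the cone is an absolute retract. We then construct continuum many independent directions in which the whole cone can be pushed, and apply Toru\'nczyk's characterization of Hilbert space. The pushing develops the idea of \cite{GS} of moving away from the identity by means of an element with very small support.

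We do not determine the cones of $V$. Our argument applies to $V$ with the metric given by the number of leaves, but that metric is not quasi-isometric to the word metric \cite{Bir}. For the word metric we do not know whether the cones of $V$ are simply connected. The best published upper bound that we know for its Dehn function is $n^6$ \cite{Lor}. It would also be interesting to know whether the cones of $F$ and $T$ are bi-Lipschitz equivalent.

\section{The proof}

Throughout, $\G$ is one of $F,T,V$, and $|g|$ is the word length with respect to a fixed finite generating set of $\G$. We use two results from the literature. The first is due to \cite{BCS} for $F$, to \cite{BCST} for $T$ and to \cite{Bir} for $V$.

\begin{Proposition}\label{prop:length}
There is a constant $C$ such that $\N(g)\le C|g|$ for all $g\ne1$ in $\G$. If $\G$ is $F$ or $T$, then also $|g|\le C\N(g)$.
\end{Proposition}

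A metric space $X$ is an \emph{absolute retract} if every continuous map to $X$ from a closed subset of a metric space extends continuously to the whole space. The \emph{density} of $X$ is the least cardinality of a dense subset. Two maps to $X$ are \emph{$\U$-close}, for an open cover $\U$, if their values at each point lie in a common member of $\U$. A family of subsets is \emph{discrete} if every point has a neighborhood meeting at most one of them.

The second result is \cite[Theorem 3.1]{Tor} (see also \cite{Tor2}), together with the fact that a contractible Hilbert manifold is homeomorphic to its model \cite{HS}.

\begin{Theorem}[Toru\'nczyk]\label{thm:tor}
Let $X$ be a complete absolute retract of infinite density $\tau$. Suppose that the following hold for every open cover $\U$ of $X$.
\begin{enumerate}
\item[(1)] Let $A$ be a discrete space of cardinality $\tau$ and let $m\ge1$. Every continuous map $[0,1]^m\times A\to X$ is $\U$-close to one under which the images of the cubes $[0,1]^m\times\{a\}$ form a discrete family.
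\item[(2)] Let $K_1,K_2,\dots$ be finite dimensional simplicial complexes with at most $\tau$ vertices. Every continuous map from their disjoint union to $X$ is $\U$-close to one under which the images of the $K_i$ form a locally finite family.
\end{enumerate}
Then $X$ is homeomorphic to $\ell^2(\tau)$.
\end{Theorem}

A \emph{chart} is a map $b=g\iota_u\colon[0,1)\to[0,1)$ with $g\in\G$. Its \emph{children} are $b\iota_0$ and $b\iota_1$. Its \emph{descendants} are the charts $b\iota_w$, including $b$ itself. The charts $\iota_u$ are called \emph{standard}. For $g\in\G$ put
$$H(g)=\{g\iota_u: u\text{ a finite binary word}\}.$$
This is an infinite binary tree with root $g$, in which $g\iota_u$ has \emph{depth} equal to the length of $u$. Given two charts in $H(g)$, either one is a descendant of the other or their images are disjoint. Define
$$\rho(g,h)=|H(g)\setminus H(h)|.$$

\begin{Lemma}\label{lem:rho}
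We have $\rho(g,h)=\N(h^{-1}g)-1$, and $\rho$ is a left-invariant metric on $\G$. Every chart of depth at least $\rho(g,h)$ in $H(g)$ belongs to $H(h)$.
\end{Lemma}

\begin{proof}
The chart $g\iota_u$ lies outside $H(h)$ exactly when $h^{-1}g\iota_u$ is not standard, that is, when $u$ is an interior vertex of the first tree in the reduced diagram of $h^{-1}g$. This gives the formula, and hence symmetry, left invariance and positivity. The triangle inequality is clear from the definition. Since $H(h)$ is closed under taking children, a chart of depth $k$ in $H(g)\setminus H(h)$ has its $k$ proper ancestors in that set too. So $k+1\le\rho(g,h)$.
\end{proof}

By Proposition \ref{prop:length}, $\rho$ is bi-Lipschitz equivalent to the word metric if $\G$ is $F$ or $T$.

A \emph{frame} is a finite set of charts whose images partition $[0,1)$. Call a listing $b_1,\dots,b_N$ of a frame \emph{ordered} if the images come in the order of the interval (when $\G=F$), or in the cyclic order (when $\G=T$). When $\G=V$, every listing counts as ordered. Given an ordered listing and a tree with leaves $u_1,\dots,u_N$ from left to right, the equations
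\begin{equation}\label{eq:glue}
g\iota_{u_i}=b_i\qquad(1\le i\le N)
\end{equation}
define an element $g\in\G$. Thus for every frame $P$ the set
$$\G(P)=\{g\in\G: P\subseteq H(g)\}$$
is non-empty and finite. For $g\in\G(P)$, the members of $P$ are the leaves of a finite subtree of $H(g)$. We denote the set of its $|P|-1$ interior vertices by $I(g)$. The rest of $H(g)$ consists of the descendants of members of $P$. Hence $\rho(g,g')=|I(g)\setminus I(g')|$ for $g,g'\in\G(P)$.

The next lemma contracts $\G(P)$ with a H\"older estimate.

\begin{Lemma}\label{lem:contract}
Let $P$ be a frame with $N$ members. There is a map
$$R\colon\G(P)\times\{0,\dots,N-1\}\to\G(P)$$
such that $R(g,0)=g$, the element $R(g,N-1)$ does not depend on $g$, and
$$\rho\big(R(g,t),R(g',t')\big)\le15\sqrt{kN},\qquad\text{where }k=\rho(g,g')+|t-t'|.$$
\end{Lemma}

\begin{proof}
Fix a linear order on the union of the sets $I(g)$, $g\in\G(P)$, in which charts whose images have larger measure come first. Let $A(g,t)$ consist of the first $t$ elements of $I(g)$. This set contains the ancestors in $H(g)$ of each of its members. So $D(g,t)=H(g)\setminus A(g,t)$ is the set of all descendants of a frame $Q(g,t)\subseteq I(g)\cup P$.

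Number the members of $P$ by $0,\dots,N-1$ according to an ordered listing. The \emph{key} of a chart in $I(g)\cup P$ is the least number of a member of $P$ which is its descendant. The members of $Q=Q(g,t)$ have distinct keys, and listing them by increasing key gives an ordered listing. (For $\G=T$, the only member whose arc can wrap around has key $0$.)

Write the keys as binary words of length $\ell=\lceil\log_2N\rceil$. For a word $w$ of length at most $\ell$, let $Q_w$ be the set of members of $Q$ whose keys begin with $w$. For non-empty $Q_w$ we define a map $b_w$ recursively:
\begin{itemize}
\item if $w$ has length $\ell$, then $b_w$ is the only member of $Q_w$;
\item if exactly one of the sets $Q_{wi}$, $i=0,1$, is non-empty, then $b_w=b_{wi}$;
\item otherwise $b_w$ is determined by $b_w\iota_0=b_{w0}$ and $b_w\iota_1=b_{w1}$.
\end{itemize}
Note that $b_w$ depends only on $w$ and the set $Q_w$. Let $R(g,t)$ be the map $b_w$ for the empty word $w$. By \eqref{eq:glue} it lies in $\G(Q)\subseteq\G(P)$. Since $Q(g,0)=\{g\}$ and $Q(g,N-1)=P$, the first two assertions hold.

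For the estimate, write $A,D,Q$ for the sets attached to $(g,t)$, and $A',D',Q'$ for those attached to $(g',t')$. Suppose first that $t=t'>0$ and that the last element of $A$ is not later than the last element of $A'$. Then $A\cap I(g')\subseteq A'$, so $|A'\setminus A|=|A\setminus A'|\le\rho(g,g')$. By symmetry, and by then changing $t'$, we get in all cases
$$|A\setminus A'|\le k,\qquad|A'\setminus A|\le k.$$
It follows that $|D\setminus D'|\le2k$ and $|D'\setminus D|\le2k$. A member of $Q\setminus Q'$ either lies in $D\setminus D'$ or is a child of a member of $D'\setminus D$. Hence $|Q\setminus Q'|\le6k$, and the symmetric difference of $Q$ and $Q'$ has at most $12k$ members.

The tree $H(R(g,t))$ consists of $D$ and the charts $b_w$ with $w$ of length less than $\ell$. At most $2k$ members of $D$ are missing from $H(R(g',t'))$. The chart $b_w$ can be missing only if $Q_w\ne Q'_w$. For each $j$, this happens for at most $\min\{2^j,12k\}\le\sqrt{12k\,2^j}$ words of length $j$. Since $2^\ell\le2N$ and $k\le2N$, the number of missing charts is at most
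$$2k+\sum_{j<\ell}\sqrt{12k\,2^j}\le3\sqrt{kN}+\frac{\sqrt{24kN}}{\sqrt2-1}\le15\sqrt{kN}.\qedhere$$
\end{proof}

From now on $X$ denotes an asymptotic cone of $(\G,\rho)$. We denote its metric by $\rho$ as well, and its base point by $o$.

The following lemma fills simplices in $X$. It is essential that the constant does not depend on the dimension.

\begin{Lemma}\label{lem:fill}
Let $K$ be any simplicial complex, with the weak topology, and let an admissible sequence $(g^v_n)$ be given for each vertex $v$. There is a continuous map $\varphi\colon K\to X$ with $\varphi(v)=[g_n^v]$ and with the following property. For every simplex $\sigma$, each $z\in\varphi(\sigma)$ has a representative $(z_n)$ such that
\begin{equation}\label{eq:keep}
|S\setminus H(z_n)|\le3\max_u|S\setminus H(g^u_n)|
\end{equation}
for all $n$ and all sets of charts $S$. Here $u$ runs over the vertices of $\sigma$. In particular, for every vertex $v$ of $\sigma$,
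\begin{equation}\label{eq:small}
\rho(\varphi(v),z)\le3\max_u\rho(\varphi(v),\varphi(u)).
\end{equation}
\end{Lemma}

\begin{proof}
Write the points of $K$ in barycentric coordinates $\lambda=(\lambda_u)$. Cut each simplex by all the hyperplanes $\sum_{u\in W}\lambda_u=2/3$, where $W$ is a set of its vertices. These subdivisions agree on common faces, so they subdivide $K$ into convex cells. The vertices of $K$ are among the cells.

For a chart $b$, let $\lambda_n(b)$ be the sum of the $\lambda_u$ over all $u$ with $b\in H(g^u_n)$. For a closed cell $e$ contained in a simplex $\sigma$, put
$$H_n(e)=\{b:\lambda_n(b)\ge2/3\text{ for all }\lambda\in e\}.$$
The cell $e$ lies on one side of each of our hyperplanes. So if $\lambda$ is any point in the relative interior of $e$, then $H_n(e)=\{b:\lambda_n(b)\ge2/3\}$. A chart outside $H_n(e)$ is therefore missing from trees $H(g_n^u)$ of total weight more than $1/3$. Summing over $b\in S\setminus H_n(e)$, we get
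\begin{equation}\label{eq:markov}
|S\setminus H_n(e)|\le3\sum_u\lambda_u|S\setminus H(g^u_n)|\le3\max_u|S\setminus H(g^u_n)|.
\end{equation}

We claim that $H_n(e)$ is the set of all descendants of a frame $P_n(e)$. It is closed under taking children. Any two of its members lie in a common tree $H(g_n^u)$, because $2/3+2/3>1$. So either one is a descendant of the other or their images are disjoint. Each member has only finitely many ancestors in the finitely many trees $H(g^u_n)$, so it descends from a maximal member. The maximal members thus have disjoint images.

Now fix a vertex $v$ of $\sigma$ and put $r_n=\max_u\rho(g^v_n,g^u_n)$. By \eqref{eq:markov}, all but at most $3r_n$ members of $H(g_n^v)$ lie in $H_n(e)$. Hence $[0,1)$ is covered by the images of at most $3r_n+1$ members of $H_n(e)$. So the maximal members form a frame $P_n(e)$, and $|P_n(e)|\le3r_n+1$. This proves the claim.

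Every $z_n\in\G(P_n(e))$ satisfies $H_n(e)\subseteq H(z_n)$, and hence satisfies \eqref{eq:keep}. Taking $S=H(g^v_n)$ gives $\rho(g^v_n,z_n)\le3r_n$. In particular such sequences $(z_n)$ are admissible. Let $X_e\subseteq X$ be the non-empty set of points which they represent.

The numbers $N_n=|P_n(e)|$ are $O(d_n)$. Let $R_n$ be the map of Lemma \ref{lem:contract} for $P_n(e)$. The estimate in that lemma shows that
$$([z_n],t)\mapsto\big[R_n(z_n,\lfloor t(N_n-1)\rfloor)\big]$$
is a well-defined continuous map $X_e\times[0,1]\to X_e$. Thus $X_e$ is contractible.

If $e'$ is a face of $e$, then $H_n(e)\subseteq H_n(e')$, so $X_{e'}\subseteq X_e$. If $e$ is a vertex $v$ of $K$, then $X_e=\{[g^v_n]\}$. We can therefore define $\varphi$ by induction on the dimension of the cells so that $\varphi(e)\subseteq X_e$ for every $e$. This map has the required properties.
\end{proof}

\begin{Corollary}\label{cor:ar}
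The space $X$ is an absolute retract. Moreover, if $f\colon A\to X$ is defined on a non-empty closed subset of a metric space and $f(A)$ has diameter $\Delta$, then the extension can be chosen with values within distance $3\Delta$ of $f(A)$.
\end{Corollary}

\begin{proof}
We follow Dugundji's construction \cite{Dug}. Let $A$ be closed and non-empty in a metric space $(Y,d)$. Choose a locally finite open cover $\{U_v\}$ of $Y\setminus A$ such that each $U_v$ lies in a ball of radius $d(y_v,A)/4$ about some point $y_v$. Choose $a_v\in A$ with $d(y_v,a_v)\le\frac54d(y_v,A)$. Then $d(y,a_v)\le2d(y,A)$ for all $y\in U_v$.

A partition of unity gives a continuous map $\kappa$ from $Y\setminus A$ to the nerve of the cover. Apply Lemma \ref{lem:fill} to the nerve, with $\varphi(v)=f(a_v)$, and extend $f$ by $\varphi\kappa$. If $a\in A$ and $y\in U_v$, then $d(a,a_v)\le3d(a,y)$. So \eqref{eq:small} and the continuity of $f$ show that the extension is continuous at $a$. The last assertion also follows from \eqref{eq:small}.
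\end{proof}

We now construct the directions in which $X$ will be pushed. The \emph{size} $\|b\|$ of a chart is the number of its non-standard descendants. Thus $\|b\|\le\rho(1,g)$ for $b\in H(g)$. We say that $b$ has \emph{type} $s$ if $2^s\le\|b\|<2^{s+1}$. Let $m_s(g)$ be the number of charts of type $s$ in $H(g)$. Then
$$|m_s(g)-m_s(h)|\le\rho(g,h),\qquad\sum_{s\ge0}m_s(g)=\rho(1,g).$$
For $\theta\in(0,1)$ put $s_n(\theta)=\lceil\theta\log_2d_n\rceil$, so that $d_n^\theta\le2^{s_n(\theta)}\le2d_n^\theta$. Define
\begin{equation}\label{eq:mu}
\mu_\theta([g_n])=\lim_\omega\frac{m_{s_n(\theta)}(g_n)}{d_n}.
\end{equation}
Each $\mu_\theta$ is a $1$-Lipschitz function on $X$. Distinct values of $\theta$ give distinct values of $s_n(\theta)$ for all large $n$, so
\begin{equation}\label{eq:sum}
\sum_{\theta\in(0,1)}\mu_\theta(x)\le\rho(o,x)\qquad(x\in X).
\end{equation}
In particular, at any point only countably many of the $\mu_\theta$ are non-zero. By continuity we obtain:
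\begin{equation}\label{eq:few}
\begin{gathered}
\text{on a subset of density at most $\tau$, where $\tau$ is infinite,}\\
\text{all but at most $\tau$ of the functions $\mu_\theta$ vanish identically.}
\end{gathered}
\end{equation}

For $s\ge1$ let $q=2^{s+1}-1$. Let $y_s\in F$ be the element whose first tree has interior vertices $0^j$, and whose second tree has interior vertices $1^j$, for $0\le j<q$. This diagram is reduced. The non-standard charts in $H(y_s)$ are the charts $y_s\iota_{0^j}$, $0\le j<q$, and their sizes are $q-j$. Exactly $2^s$ of them have type $s$.

For a standard chart $c$, let $y_s^c\in F$ be the copy of $y_s$ on the image of $c$. That is, $y^c_sc=cy_s$, and $y_s^c$ is the identity off that image. A descendant $cy_s\iota_w$ is standard exactly when $y_s\iota_w$ is. So $cy_s$ also has exactly $2^s$ descendants of type $s$. We call this set of charts the \emph{marker} at $c$.

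\begin{Lemma}\label{lem:mark}
Let $c_1,\dots,c_r\in H(g)$ be standard charts with disjoint images, having altogether $p$ proper ancestors in $H(g)$. Put $g'=y_s^{c_1}\cdots y_s^{c_r}g$. Then $H(g')$ contains the markers at $c_1,\dots,c_r$, the element $g^{-1}g'$ lies in $F$, and
$$\rho(g,g')\le p+2^{s+1}r.$$
\end{Lemma}

\begin{proof}
Write $c_i=g\iota_{w_i}$. Then $g'\iota_{w_i}=c_iy_s$, and $g^{-1}g'$ is the product of the copies of $y_s$ on the intervals $[w_i)$. This gives the first two assertions. If $[u)$ is disjoint from all the $[w_i)$, then $g'\iota_u=g\iota_u$. A standard descendant of $c_iy_s$ is a descendant of $c_i$, so it lies in $H(g)$. The remaining members of $H(g')$ are the $p$ proper ancestors of the charts $c_iy_s$, and fewer than $2^{s+1}$ non-standard descendants of each $c_iy_s$.
\end{proof}

Next we place markers so that nearby elements share most of them. The charts in $H(g)$ whose images contain $0$ form a ray starting at the root. All but finitely many of them are standard. So we can number them by consecutive integers,
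$$b^i(g),\qquad i\ge e(g),$$
in a unique way such that $b^i(g)=\iota_{0^i}$ for all large $i$. Here $b^{e(g)}(g)=g$ is the root. Let $a^i(g)$ be the child of $b^i(g)$ other than $b^{i+1}(g)$.

For each chart $a$, fix a standard descendant $c(a)$ lying as few levels below $a$ as possible. It lies at most $\log_2(\|a\|+1)$ levels below $a$, since all descendants on earlier levels are non-standard.

Let $L\ge0$ be an integer. Define $g[s,L]$ by applying Lemma \ref{lem:mark} to the charts $c(a^i(g))$, where $i$ runs over the multiples of $2^s$ with $e(g)\le i<e(g)+L$. Let $M(g,s,L)$ be the union of the corresponding markers. It is a set of charts of type $s$ in $H(g[s,L])$.

\begin{Lemma}\label{lem:share}
For all $g,h\in\G$ and $L,L'\ge0$ the following hold.
\begin{enumerate}
\item[(1)] $|M(g,s,L)|\ge L-2^s$.
\item[(2)] $\rho(g,g[s,L])\le L+(2^{-s}L+1)\big(2^{s+1}+\log_2(\rho(1,g)+1)\big)$.
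\item[(3)] $|M(g,s,L)\setminus H(h[s,L'])|\le2\rho(g,h)+|L-L'|+2^{s+1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The number $r$ of indices used differs from $2^{-s}L$ by at most $1$. This gives (1). The proper ancestors of the charts $c(a^i(g))$ are at most $L$ charts on the ray, together with at most $\log_2(\rho(1,g)+1)$ further charts for each $i$. So (2) follows from Lemma \ref{lem:mark}.

For (3), let $k=\rho(g,h)$. By Lemma \ref{lem:rho}, the chart $b^{e(g)+k}(g)$ lies in $H(h)$. Its image contains $0$, so it lies on the ray of $h$. It has the same number there, because that number is determined by its descendants. Hence $e(h)\le e(g)+k$, and $a^i(g)=a^i(h)$ for all $i\ge e(g)+k$. By symmetry $e(h)\ge e(g)-k$. Thus every multiple $i$ of $2^s$ with
$$e(g)+k\le i<e(g)+L-k-|L-L'|$$
is used for both $g[s,L]$ and $h[s,L']$, and gives the same marker in both. The other indices used for $g[s,L]$ lie in two intervals of total length $2k+|L-L'|$. There are at most $2^{-s}(2k+|L-L'|)+2$ of them, and each accounts for $2^s$ charts.
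\end{proof}

The elements $g[s,L]$ and $h[s,L']$ need not be close when $g$ and $h$ are. Part (3), together with \eqref{eq:keep}, makes up for this.

\begin{Proposition}\label{prop:push}
Let $\theta\in(0,1)$ and let $\delta\colon X\to[0,\infty)$ be continuous. There is a continuous map $\psi\colon X\to X$ such that for all $x\in X$,
$$\rho(x,\psi(x))\le\delta(x)\qquad\text{and}\qquad\mu_\theta(\psi(x))\ge\frac{\delta(x)}{50}.$$
\end{Proposition}

\begin{proof}
Put $\varepsilon=\delta/22$ and $U=\{x:\varepsilon(x)>0\}$. Choose a locally finite open cover $\{U_v\}$ of $U$ by non-empty sets so small that
$$\rho(x,x')\le\frac{\varepsilon(x)}{100},\qquad|\varepsilon(x)-\varepsilon(x')|\le\frac{\varepsilon(x)}{100}\qquad\text{for all }x,x'\in U_v.$$
Let $K$ be its nerve, and let $\kappa\colon U\to K$ be given by a partition of unity. Choose points $x_v=[g^v_n]\in U_v$. Put
$$s_n=s_n(\theta),\qquad L^v_n=\lfloor\varepsilon(x_v)d_n\rfloor,\qquad h^v_n=g^v_n[s_n,L^v_n].$$
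We have $2^{s_n}=o(d_n)$ and $\log d_n=o(2^{s_n})$. So by Lemma \ref{lem:share}(2), the sequence $(h^v_n)$ is admissible and $\rho(x_v,[h^v_n])\le3\varepsilon(x_v)$.

Let $\varphi\colon K\to X$ be the map given by Lemma \ref{lem:fill} for the sequences $(h^v_n)$. Define $\psi=\varphi\kappa$ on $U$, and $\psi(x)=x$ off $U$.

Fix $x\in U$ and write $\varepsilon$ for $\varepsilon(x)$. Let $\sigma$ be the simplex spanned by the $v$ with $x\in U_v$, so that $\psi(x)\in\varphi(\sigma)$. Each vertex $v$ of $\sigma$ satisfies $\rho(x,\varphi(v))\le3.04\,\varepsilon$. By \eqref{eq:small},
$$\rho(x,\psi(x))\le3.04\,\varepsilon+3\cdot6.08\,\varepsilon\le\delta(x).$$
This also shows that $\psi$ is continuous at the points outside $U$.

Now fix a vertex $v$ of $\sigma$ and put $S_n=M(g^v_n,s_n,L^v_n)$. By Lemma \ref{lem:share}(1),
$$\lim_\omega\frac{|S_n|}{d_n}\ge\varepsilon(x_v)\ge0.99\,\varepsilon.$$
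By Lemma \ref{lem:share}(3), for each of the finitely many vertices $u$ of $\sigma$,
$$\lim_\omega\frac{|S_n\setminus H(h^u_n)|}{d_n}\le2\rho(x_u,x_v)+|\varepsilon(x_u)-\varepsilon(x_v)|\le0.06\,\varepsilon.$$
All charts in $S_n$ have type $s_n$. So \eqref{eq:keep} gives
$$\mu_\theta(\psi(x))\ge0.99\,\varepsilon-3\cdot0.06\,\varepsilon\ge\frac{\delta(x)}{50}.\qedhere$$
\end{proof}

\begin{Theorem}\label{thm:main}
Let $\G$ be $F$, $T$ or $V$. Every asymptotic cone $X$ of $(\G,\rho)$ is homeomorphic to $\ell^2(\cc)$.
\end{Theorem}

\begin{proof}
The space $X$ is complete, and it is an absolute retract by Corollary \ref{cor:ar}. It has at most $\cc$ points, since $\G$ is countable. By Proposition \ref{prop:push}, none of the functions $\mu_\theta$ vanishes identically. So \eqref{eq:few} shows that the density of $X$ is exactly $\cc$. It remains to check the two conditions of Theorem \ref{thm:tor}.

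Let $\U$ be an open cover of $X$, and put
$$\delta(x)=\tfrac12\sup_{U\in\U}\min\{1,\rho(x,X\setminus U)\}.$$
This function is positive and $\frac12$-Lipschitz. The closed ball of radius $\delta(x)$ about $x$ lies in a member of $\U$. For each $\theta$, let $\psi_\theta$ be the map given by Proposition \ref{prop:push}. It is $\U$-close to the identity. Put $\eta=\delta/75$. Since $\delta(\psi_\theta(x))\le\frac32\delta(x)$, the image of $\psi_\theta$ lies in
$$Z_\theta=\{y\in X:\mu_\theta(y)\ge\eta(y)\}.$$

The family $\{Z_\theta\}$ is locally finite. Indeed, suppose that $y\in Z_\theta$ and $\rho(x,y)<\eta(x)/4$. As $\mu_\theta$ and $\eta$ are $1$-Lipschitz,
$$\mu_\theta(x)\ge\eta(x)-2\rho(x,y)\ge\eta(x)/2.$$
By \eqref{eq:sum}, for fixed $x$ this holds for only finitely many $\theta$.

To get condition (2), choose distinct $\theta_1,\theta_2,\dots$ and compose the given map on $K_i$ with $\psi_{\theta_i}$.

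For condition (1), index the given maps $f_a\colon[0,1]^m\to X$ by the ordinals $a<\cc$. We choose numbers $\theta_a$ by transfinite induction, and put $C_a=\psi_{\theta_a}f_a([0,1]^m)$. At stage $a$, the union of the compact sets $C_b$ with $b<a$ has density at most $\max\{|a|,\aleph_0\}<\cc$. By \eqref{eq:few} we can choose $\theta_a$ so that $\mu_{\theta_a}$ vanishes on this union.

The function $\mu_{\theta_a}$ is positive on $C_a$. Hence the sets $C_a$ are pairwise disjoint and the numbers $\theta_a$ are distinct. Since $C_a\subseteq Z_{\theta_a}$, the family $\{C_a\}$ is locally finite. A locally finite family of disjoint closed sets is discrete, so the maps $\psi_{\theta_a}f_a$ are as required.
\end{proof}

For $F$ and $T$, the cones for $\rho$ and for the word metric are bi-Lipschitz equivalent by Proposition \ref{prop:length}. This gives the main result.

\begin{Corollary}\label{cor:main}
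Every asymptotic cone of $F$ and every asymptotic cone of $T$ is homeomorphic to $\ell^2(\cc)$.
\end{Corollary}

The next theorem is the higher dimensional form of linear divergence. The case $k=0$ says that the cones have no cut points.

\begin{Theorem}\label{thm:div}
Let $\G$ be $F$ or $T$. There is a constant $\Lambda$ with the following property. Let $(Y,d)$ be an asymptotic cone of $\G$ for the word metric, let $p\in Y$, let $0<r\le r'$ and let $k\ge0$. Then every continuous map
$$S^k\to\{y:r\le d(p,y)\le r'\}$$
extends to a continuous map
$$B^{k+1}\to\{y:r/\Lambda\le d(p,y)\le\Lambda r'\}.$$
\end{Theorem}

\begin{proof}
By homogeneity and Proposition \ref{prop:length}, it suffices to prove this for $(X,\rho)$ with $p=o$. By Corollary \ref{cor:ar}, the given map extends to a map of $B^{k+1}$ into the closed ball of radius $7r'$ about $o$.

Apply Proposition \ref{prop:push} with any $\theta$ and with $\delta(x)=\max\{0,r-\rho(o,x)\}$. The resulting map $\psi$ fixes every $x$ with $\rho(o,x)\ge r$, and maps the closed ball of radius $r$ about $o$ into itself. If $\rho(o,x)\ge3r/4$, then $\rho(o,\psi(x))\ge r/2$. Otherwise
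$$\rho(o,\psi(x))\ge\mu_\theta(\psi(x))\ge r/200.$$
Composing the extension with $\psi$ gives the required map.
\end{proof}

Finally we consider $V$ with its word metric.

\begin{Theorem}\label{thm:V}
Let $Y$ be an asymptotic cone of $V$ for the word metric, and let $S\subseteq Y$ have density less than $\cc$. Then $Y\setminus S$ is path connected.
\end{Theorem}

\begin{proof}
By Proposition \ref{prop:length}, formula \eqref{eq:mu} defines Lipschitz functions on $Y$, and they satisfy \eqref{eq:few}. Choose $\theta$ such that $\mu_\theta$ vanishes on $S$. It suffices to join any two points $[g_n]$ and $[h_n]$ by a path on which $\mu_\theta$ is positive, except perhaps at the endpoints. We omit the index $n$ from group elements and charts, and write $s=s_n(\theta)$.

Let $c$ be a standard chart and let $0\le j\le d_n/2^s$. Define $t_j(c)\in F$ to be the product of the elements $y_s^{c'}$, where $c'$ runs over the first $j$ descendants of $c$ lying $\lceil\log_2d_n\rceil$ levels below $c$. Write $t(c)$ for the last of the elements $t_j(c)$. By Lemma \ref{lem:mark},
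\begin{equation}\label{eq:carry}
m_s(t_j(c)z)\ge j2^s\qquad\text{whenever }c\in H(z).
\end{equation}
Suppose in addition that $c$ has depth $O(\log d_n)$ in $H(z)$. By the same lemma, $t_{j+1}(c)z$ is obtained from $t_j(c)z$ by right multiplication by an element of $F$ with $O(2^s)$ leaves. By Proposition \ref{prop:length} for $F$, their word distance is $O(2^s)$. So the elements $t_j(c)z$ define a Lipschitz path in $Y$, parametrized by $\tau=\lim_\omega j2^s/d_n\in[0,1]$. By \eqref{eq:carry}, $\mu_\theta\ge\tau$ along it. We call it the \emph{growth path} of $c$ at $z$.

Now let $\gamma$ be an edge path of length $O(d_n)$ through an element $z$ of length $O(d_n)$. Only $O(d_n)$ members of $H(z)$ are non-standard or are missing from $H(z')$ for some vertex $z'$ of $\gamma$. Hence each child of the root of $H(z)$ has a standard descendant, of depth $O(\log d_n)$, which belongs to $H(z')$ for all vertices $z'$ of $\gamma$. Call such a chart \emph{good} for $(\gamma,z)$.

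Let $\gamma$ be a geodesic from $g$ to $h$, and let $c$ be good for $(\gamma,g)$. Let $\gamma'$ be a geodesic from $t(c)h$ to $h$. Its length is $O(d_n)$, as one sees by passing through $t(c)g$ and $g$. The chart $c$ descends from one child of the root of $H(h)$. Choose a chart $c'$ which is good for $(\gamma',h)$ and descends from the other child. Then $c$ and $c'$ have disjoint images, and $c'$ has the same depth in $H(t(c)h)$ as in $H(h)$. Consider the path
$$g\ \longrightarrow\ t(c)g\ \longrightarrow\ t(c)h\ \longrightarrow\ t(c')t(c)h\ \longrightarrow\ t(c')h\ \longrightarrow\ h.$$
Its five pieces are the growth path of $c$ at $g$, the translate $t(c)\gamma$, the growth path of $c'$ at $t(c)h$, the translate $t(c')\gamma'$, and the reversed growth path of $c'$ at $h$.

On the first and last pieces, $\mu_\theta$ is positive away from the endpoints $[g_n]$ and $[h_n]$. On the second and fourth, $\mu_\theta\ge1$ by \eqref{eq:carry}. On the third, $\mu_\theta\ge1$ because the markers inside the image of $c$ are not changed.
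\end{proof}

\begin{thebibliography}{99}

\bibitem{Bir} J.-C. Birget, \emph{The groups of Richard Thompson and complexity}, Internat. J. Algebra Comput. 14 (2004), 569--626.

\bibitem{Bur} J. Burillo, \emph{Quasi-isometrically embedded subgroups of Thompson's group $F$}, J. Algebra 212 (1999), 65--78.

\bibitem{BCS} J. Burillo, S. Cleary, M. Stein, \emph{Metrics and embeddings of generalizations of Thompson's group $F$}, Trans. Amer. Math. Soc. 353 (2001), 1677--1689.

\bibitem{BCST} J. Burillo, S. Cleary, M. Stein, J. Taback, \emph{Combinatorial and metric properties of Thompson's group $T$}, Trans. Amer. Math. Soc. 361 (2009), 631--652.

\bibitem{CFP} J. Cannon, W. Floyd, W. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem{DMS} C. Dru\c tu, S. Mozes, M. Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. 362 (2010), 2451--2505.

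\bibitem{Dug} J. Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. 1 (1951), 353--367.

\bibitem{DP} A. Dyubina, I. Polterovich, \emph{Explicit constructions of universal $\mathbb R$-trees and asymptotic geometry of hyperbolic spaces}, Bull. London Math. Soc. 33 (2001), 727--734.

\bibitem{Farley} D. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. 2003, no. 45, 2409--2414.

\bibitem{GS} G. Golan, M. Sapir, \emph{Divergence of Thompson groups}, arXiv:1709.08144.

\bibitem{Guba} V. Guba, \emph{The Dehn function of Richard Thompson's group $F$ is quadratic}, Invent. Math. 163 (2006), 313--342.

\bibitem{HS} D. Henderson, R. Schori, \emph{Topological classification of infinite dimensional manifolds by homotopy type}, Bull. Amer. Math. Soc. 76 (1970), 121--124.

\bibitem{Hughes} B. Hughes, \emph{Local similarities and the Haagerup property}, with an appendix by D. Farley, Groups Geom. Dyn. 3 (2009), 299--315.

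\bibitem{Lor} A. Lorrain, \emph{The Dehn function of Thompson's group $V$ is at most sextic}, arXiv:2608.03813.

\bibitem{MM} T. Margush, F. R. McMorris, \emph{Consensus $n$-trees}, Bull. Math. Biol. 43 (1981), 239--244.

\bibitem{Mig} M. Migliorini, \emph{Thompson's group $T$ has quadratic Dehn function}, arXiv:2410.23088.

\bibitem{Mor} D. R. Morrison, \emph{PATRICIA: practical algorithm to retrieve information coded in alphanumeric}, J. ACM 15 (1968), 514--534.

\bibitem{OS} A. Olshanskii, M. Sapir, \emph{A finitely presented group with two non-homeomorphic asymptotic cones}, Internat. J. Algebra Comput. 17 (2007), 421--426.

\bibitem{Pansu} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983), 415--445.

\bibitem{Pap} P. Papasoglu, \emph{On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality}, J. Differential Geom. 44 (1996), 789--806.

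\bibitem{Sheng} X. Sheng, \emph{Divergence properties of the generalised Thompson groups and the braided-Thompson groups}, arXiv:2106.15571.

\bibitem{Sisto} A. Sisto, \emph{Tree-graded asymptotic cones}, Groups Geom. Dyn. 7 (2013), 697--735.

\bibitem{Tor} H. Toru\'nczyk, \emph{Characterizing Hilbert space topology}, Fund. Math. 111 (1981), 247--262.

\bibitem{Tor2} H. Toru\'nczyk, \emph{A correction of two papers concerning Hilbert manifolds}, Fund. Math. 125 (1985), 89--93.

\end{thebibliography}

\end{document}
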